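# The stable Chow ring of the moduli space of curves

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the analogue of Mumford's conjecture for algebraic cycles modulo rational equivalence: the inverse limit over the genus of the rational Chow rings of the moduli spaces of curves is $\mathbb Q[\kappa_1,\kappa_2,\dots]$. We deduce that the Givental–Teleman classification holds in the Chow ring, answering a question of Buryak, Janda and Pandharipande.

## 1. Introduction

Di Lorenzo and Pirisi [DP] compute cohomological invariants, which are codimension zero Chow groups with coefficients, for stacks of hyperelliptic curves. Like most computations of cycles on moduli of curves, theirs relies on writing the curves by equations with free coefficients. This is impossible for general curves of large genus, since $\mathcal M_g$ is then of general type. This paper treats general curves, for rational Chow groups of every codimension, in the limit $g\to\infty$.

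### Previous results

In cohomology, Harer proved that $H^i(\mathcal M_g,\mathbb Q)$ stabilizes. Madsen and Weiss [MW] proved Mumford's conjecture that the stable ring is $\mathbb Q[\kappa_1,\kappa_2,\dots]$, and Looijenga [Lo] treated marked points. Teleman [Te] used these results to classify semisimple cohomological field theories.

Much less is known for Chow groups.

* $CH^*(\mathcal M_g)$ is generated by the $\kappa_i$ for $g\le 9$ (Mumford, Faber, Izadi, Penev–Vakil, Canning–Larson), but not for $g=12$ (van Zelm). See [La].
* For large $g$, the group $CH^1$ is known by Harer's work.
* Canning and Larson [CL] prove stabilization results for Hurwitz spaces of degree at most $5$, and note that no analogue is known for $\mathcal M_g$.
* Teleman's formula is known in Chow for theories accessible by torus localization; see for example [Ja].

Whether the stable results and Teleman's classification hold in the Chow ring is asked in [BJP]. The second question is also Question 9 of [Pa].

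### New results

We work over an algebraically closed field $K$ of characteristic zero. Chow groups have rational coefficients.

For $g\ge2$, let $N_{g,n}$ be the moduli space of smooth genus $g$ curves $C$ with distinct points $\infty,p_1,\dots,p_n$ and a nonzero tangent vector at $\infty$. It is a smooth variety, the algebraic model for surfaces with one boundary circle, and
$$CH^*(N_{g,n})=CH^*(\mathcal M_{g,n+1})/(\psi_\infty).$$
Put $N_g=N_{g,0}$. Attaching a genus one curve at $\infty$ defines the *stabilization map* $s:CH^*(N_{g+1,n})\to CH^*(N_{g,n})$ (see §2, and [HL, §4] for the cohomological version). Let
$$\Lambda_n=\mathbb Q[\kappa_1,\kappa_2,\dots;\psi_1,\dots,\psi_n],$$
where $\kappa_l$ is the push-forward of $c_1(\omega)^{l+1}$ from the universal curve and $\psi_i$ is the cotangent class at $p_i$.

**Theorem A.** *Fix $n,k\geq0$, and let $W$ be any variety.*

1. *For each $g\geq 2$ and all $G\gg0$, the image of $s^{G-g}:CH^k(N_{G,n}\times W)\to CH^k(N_{g,n}\times W)$ equals the image of $(\Lambda_n\otimes CH^*W)^k$.*
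2. *For all $G\gg0$, the map $(\Lambda_n\otimes CH^*W)^k\to CH^k(N_{G,n}\times W)$ is injective.*

*The bounds on $G$ do not depend on $W$ or $K$. In particular, degree by degree,*
$$\varprojlim_g CH^*(N_{g,n})=\mathbb Q[\kappa_1,\kappa_2,\dots;\psi_1,\dots,\psi_n].$$

Thus a cycle class on $N_{g,n}$ is tautological if and only if it extends to every higher genus. The proof uses neither Harer stability nor the Madsen–Weiss theorem. We do not prove that $s$ is an isomorphism for $g\gg k$, and we do not treat torsion coefficients. The limit statement is enough for the following application.

**Theorem B.** *Over $\mathbb C$, every semisimple Chow field theory with unit equals $R.\omega$ in the Chow ring, where $\omega$ is its topological part and $R$ is the $R$-matrix of its image in cohomology. In particular it takes values in the tautological rings $R^*(\overline{\mathcal M}_{g,n})\subset CH^*(\overline{\mathcal M}_{g,n})$.*

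**Corollary C.** *Witten's $r$-spin classes and the Chern characters of the Verlinde bundles are tautological in $CH^*(\overline{\mathcal M}_{g,n})$. Their $R$-matrix formulas ([Pa, §2], [MOPPZ]) hold modulo rational equivalence.*

### Method

Over an affine bundle on $N_g$, the universal curve has a singular plane model, and these plane curves move in an affine space. So a class of positive codimension on the stack of singular curves vanishes on the plane models. We show that the values of a stable class on a curve and on its plane model differ by a term that comes from the singularities. That term is tautological, by induction on the codimension.

Several ingredients come from elsewhere. Section 3 uses the smash nilpotence of Voevodsky [Vo] and Voisin, in a way suggested by Gross–Schoen modified diagonals and by the contractibility of the Ran space (Beilinson–Drinfeld). Functions with a single pole also appear in Bianchi's proof of Mumford's conjecture [DaP]. Encoding singularities in Hilbert schemes follows Göttsche, Li–Tzeng and Rennemo. Section 6 uses the covering construction of Kodaira, Atiyah, Miller and Morita. Section 7 uses Teleman's stratification.

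## 2. Stabilization

We use intersection theory as in [Fu], and [EG] for quotient stacks. Varieties are irreducible, and $CH^k$ denotes cycles of codimension $k$. The phrase "$G\gg0$" always refers to a bound that depends only on numerical data. If $\alpha$ is a class on a smooth stack of curves and $C$ is a family of such curves, $\alpha(C)$ denotes the operational class pulled back to the base.

Call a stable pointed curve over $K$ *totally rational* if all its components have geometric genus zero. Graber and Vakil [GV] proved that the tautological part of $CH_0(\overline{\mathcal M}_{h,r})$ is one-dimensional. Let $o$ be its generator of degree one. Every totally rational curve has class $o$.

Fix a smooth two-pointed genus one curve $E$, with a nonzero tangent vector at the second point. Let $E^h$ be the chain of $h$ copies of $E$. Since $\overline{\mathcal M}_{1,2}$ is unirational, $E$ has class $o$, and hence so does $E^h$. The restriction of a class on $S\times\overline{\mathcal M}_{h,r}$ to $S\times\{D\}$ depends only on the class of $D$ in $CH_0$. So, when we attach a fixed curve to a family, **totally rational curves and chains $E^h$ with the same genus and markings are interchangeable.**

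We need stabilization in a relative setting. A *flag of length $n$* over $T$ is a chain of closed immersions
$$\emptyset=Z_0\subset Z_1\subset\dots\subset Z_n=Z,$$
where $Z_i$ is finite flat of degree $i$ over $T$ and the geometric fibres of $Z$ are curvilinear, meaning that they embed in a smooth curve. The action of $\mathcal O_Z$ on the line bundle $\ker(\mathcal O_{Z_i}\to\mathcal O_{Z_{i-1}})$ defines a section $z_i:T\to Z$. These sections cover the support of $Z$.

Given a flag over a variety $T$, let $X_g(T)$ parametrize a point $t\in T$, a curve $C\in N_g$, and a closed immersion $Z_t\hookrightarrow C\setminus\infty$. It is open in a Weil restriction, and is smooth over $N_g\times T$ with nonempty irreducible fibres. Write $\pi:X_g(T)\to T$ for the projection. The ring $\Lambda_n$ acts on $CH^*(X_g(T))$, with $\psi_i$ the cotangent class of $C$ at $z_i$. If the sections $z_i$ are disjoint, then $X_g(T)=N_{g,n}\times T$.

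Enlarge $N_{g+1}$ to a smooth Deligne–Mumford stack $N^+_{g+1}$ by adding the divisor $\partial$ of one-nodal curves $C\cup E'$. Here $C$ is smooth of genus $g$, and $E'$ is smooth of genus one and contains $\infty$. Define $X^+_{g+1}(T)$ as above, requiring $Z_t$ to lie in $C$ minus the node when the curve is in $\partial$.

Let $\iota:N_g\to\partial\subset N^+_{g+1}$ send $C$ to $C\cup E$. The base change of $X^+_{g+1}(T)$ along $\iota$ is $X_g(T)$. Define
$$s:CH^k(X_{g+1}(T))\to CH^k(X_g(T))$$
by extending a class to $X^+_{g+1}(T)$ and applying the Gysin map $\iota^!$. The tangent vector at $\infty$ trivializes $\iota^*\mathcal O(\partial)$. So $\iota^!$ kills classes supported over $\partial$, and $s$ is well defined.

The standard compatibilities of Gysin maps give the following properties.

* The map $s$ commutes with proper push-forward and flat pull-back in $T$, with field extensions, and with pull-back along the smooth maps that forget part of $Z$.
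* It preserves fundamental classes, and $s(\beta\cap\gamma)=\iota^*\beta\cap s\gamma$ for operational classes $\beta$ on $X_{g+1}^+(T)$. Since $\iota^*\kappa_l=\kappa_l+\psi_\infty^l=\kappa_l$, it is $\Lambda_n$-linear. Also $s\pi^*=\pi^*$.
* If $\alpha$ is a class on $\overline{\mathcal M}_{g+h,n+1}\times W$, then $s^h$ of its pull-back to $N_{g+h,n}\times W$ is its pull-back along $C\mapsto C\cup E^h$.

We will prove the following statement by induction on $k$, for all $K$ at once.

> $(\ast_k)$ For all $g,n$ and all $G\gg0$, the group $s^{G-g}CH^k(N_{G,n})$ lies in the image of $\Lambda_n$.

The statement $(\ast_0)$ is trivial. Let $F^cCH^k(X_G(T))$ be the subgroup spanned by cycles supported over closed subsets of $T$ of codimension at least $c$.

**Lemma 2.1.** *Let $c\geq0$, and assume $(\ast_j)$ for all $j\le k-c$. Given $g$ and $n$, for $G\gg0$ and every flag of length $n$ over a variety $T$,*
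$$s^{G-g}F^cCH^k(X_G(T))\subset\Lambda_n\cdot\pi^*CH^*(T).$$

*Proof.* We use descending induction on $c$, starting from $F^{k+1}=0$. Choose a genus $g'$ for which the conclusion holds for $c+1$. It suffices to treat the push-forward of a class $\gamma\in CH^{k-c}(X_G(V))$, where $V\subset T$ is a subvariety of codimension $c$.

Over $L=\overline{K(V)}$, the scheme $Z$ is a disjoint union of $r\le n$ schemes $\operatorname{Spec}L[t]/(t^{m_i})$. So the geometric generic fibre of $X_G(V)\to V$ is a tower of $\mathbb G_m$-torsors and affine bundles over $N_{G,r,L}$. All its Chow classes are therefore pulled back from $N_{G,r,L}$.

By $(\ast_{k-c})$, for $G\gg0$ there is $P\in\Lambda_n$ such that $s^{G-g'}\gamma-P\cap[X_{g'}(V)]$ vanishes on the geometric generic fibre. As the coefficients are rational, this class vanishes over a dense open subset of $V$. Hence the push-forward of $s^{G-g'}\gamma$ lies in $P\cdot\pi^*[V]+F^{c+1}$. Now apply $s^{g'-g}$. ∎

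## 3. Moving marked points off the curve

Let $\mathcal C\to S$ be a smooth projective family of curves of genus $g\geq2$ over a variety, with sections $p$ and $q$. Write $\mathcal C^m$ for the fibre power. For $I\subset[m]=\{1,\dots,m\}$, let $\sigma_I:S\to\mathcal C^m$ have $i$-th coordinate $p$ if $i\in I$, and $q$ otherwise.

**Lemma 3.1.** *If $m=2g(\dim S+1)$, then $\sum_I(-1)^{|I|}\sigma_{I*}[S]=0$.*

*Proof.* Over a field, the zero-cycle $([q]-[p])^{\times2g}$ is symmetric. Its vanishing can therefore be checked in $CH_0(\operatorname{Sym}^{2g}C)=CH_0(\operatorname{Jac}C)$. There it is zero by Bloch's theorem [Bl]: on a $g$-dimensional abelian variety, any Pontryagin product of $g+1$ zero-cycles of degree zero vanishes.

In general, let $\tau=q_*-p_*:CH_*(\mathcal C^r)\to CH_*(\mathcal C^{r+1})$, where each section is appended as the last coordinate. On each fibre, $\tau$ is the exterior product with $[q]-[p]$. So $\tau^{2g}$ takes a class supported over a closed subset of $S$ of dimension $a$ to a class supported over one of dimension less than $a$. Hence $\tau^m[S]=0$. ∎

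Let $G>g$ and $\alpha\in CH^*(\overline{\mathcal M}_{G,n+1})$. For $B\subset[n]$, define $\alpha_B\in CH^*(N_{g,n})$ by evaluating $\alpha$ on the following family. Keep the markings $p_i$ with $i\in B$ and forget the other $p_i$. Then attach at $\infty$ a fixed totally rational curve of genus $G-g$, which carries the new point $\infty$ and the markings outside $B$.

Thus $\alpha_{[n]}=s^{G-g}\alpha$, while $\alpha_\emptyset$ is pulled back from $N_g$.

**Proposition 3.2.** *Given $g$ and $n$, for $G\gg0$ and all $\alpha$,*
$$\alpha_{[n]}\equiv\alpha_\emptyset \pmod{(\psi_1,\dots,\psi_n)}.$$

*Proof.* For $b\notin B$, define $\alpha_B^b$ like $\alpha_B$, except that the connected totally rational curve has genus $G-g-1$ and is attached at both $\infty$ and $p_b$. We claim that for every $B$ and every $b\in[n]$,
$$\alpha_B\equiv\alpha^b_{B\setminus b}\pmod{\psi_b}.\tag{1}$$
Applying (1) to $B$ and to $B\setminus b$ gives $\alpha_B\equiv\alpha_{B\setminus b}$, and the proposition follows.

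Put $S=N_{g,n}$, $p=p_b$ and $q=\infty$. Take $m$ as in Lemma 3.1, and let $G\ge g+m$. Let
$$\mathcal C[m]=S\times_{\overline{\mathcal M}_{g,n+1}}\overline{\mathcal M}_{g,n+1+m}$$
be the Fulton–MacPherson space of $m$ further points $q_1,\dots,q_m$. It is smooth, and $\rho:\mathcal C[m]\to\mathcal C^m$ is an isomorphism over the locus where all the points are distinct.

Define $\mu:\mathcal C[m]\to\overline{\mathcal M}_{G,n+1}$ as follows. Forget the $p_i$ with $i\notin B$. Then attach one fixed totally rational curve of genus $G-g-m$ at all the points $\infty,q_1,\dots,q_m$. This curve carries the new $\infty$ and the markings outside $B$. Choose $\Xi\in CH^*(\mathcal C^m)$ such that $\mu^*\alpha-\rho^*\Xi$ is supported on the boundary.

Lift $\sigma_I$ to $\tilde\sigma_I:S\to\mathcal C[m]$ by attaching fixed smooth rational tails. If $I\ne\emptyset$, one tail carries $p_b$ and the $q_i$ with $i\in I$. If $I\neq[m]$, another carries $\infty$ and the remaining $q_i$.

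Each boundary divisor either misses the image of $\tilde\sigma_I$ or contains it. In the second case its normal bundle pulls back with first Chern class $-\psi_b$ or $-\psi_\infty=0$. Hence
$$\sigma_I^*\Xi\equiv\tilde\sigma_I^*\mu^*\alpha\pmod{\psi_b}.$$
The tails and the attached curve together form a fixed connected totally rational curve. So the right side equals $\alpha_B$ for $I=\emptyset$, and equals $\alpha^b_{B\setminus b}$ for every $I\ne\emptyset$.

By Lemma 3.1 and the projection formula, $\sum_I(-1)^{|I|}\sigma_I^*\Xi=0$. Since $\sum_{I\neq\emptyset}(-1)^{|I|}=-1$, this gives (1). ∎

## 4. A parameter space for singularities

Fix $\delta,\nu\ge1$ and put $n=2\delta$. Let $Y$ be the total space of $\mathcal O(1)^{\oplus\nu}$ on $\mathbb P^2$. Let $J$ be the scheme of flags of length $n$ embedded in $Y$; it is open in a nested Hilbert scheme. Let $\zeta_i$ be the pull-back of the hyperplane class along $z_i:J\to Y\to\mathbb P^2$, and let $\Delta_{ij}=\{z_i=z_j\}$.

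**Lemma 4.1.** *$J$ is a smooth variety, and the $\Delta_{ij}$ are smooth divisors. The ring $CH^*(J)$ is generated by the $\zeta_i$ and the $\Delta_{ij}$.*

*Proof.* Let $J'$ parametrize a point of $J$ together with a function $t$ on $Z$ that embeds $Z$ in $\mathbb A^1$. Then $J'\to J$ is smooth and surjective. Flags in $\mathbb A^1$ are parametrized by $\mathbb A^n$, with coordinates $t_i=t(z_i)$. The map $J'\to\mathbb A^n$ parametrizes embeddings of these flags in $Y$, so it is smooth with irreducible fibres. Thus $J$ is a smooth variety, and $\Delta_{ij}$ pulls back to $\{t_i=t_j\}$.

Stratify $J$ by the partition of $[n]$ that records which $z_i$ coincide. By the description above, the closure of each stratum is a transverse intersection of some of the $\Delta_{ij}$. By the localization sequence, it suffices to show that the $\zeta_i$ and $\Delta_{ij}$ generate the Chow ring of each stratum.

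A stratum is open in a product, over the blocks of the partition, of spaces of curvilinear subschemes of $Y$ supported at one point. Such a space is $Y$ in length one. In greater length it is a tower of affine bundles over $\mathbb P(T_Y)$. So the Chow ring of the stratum is generated by the $\zeta_i$ and the classes of the cotangent lines of the nonreduced components of $Z$. For $i\ne j$ in the same block, the map $f\mapsto f(z_i)-f(z_j)$ identifies this cotangent line with the conormal line of $\Delta_{ij}$. ∎

For a point of $J$, let $Z'$ be the scheme-theoretic image of $Z$ in $\mathbb P^2$. Its length is the rank of $H^0(\mathbb P^2,\mathcal O(n))\to H^0(Z,\mathcal O(n))$. So the locus $J_1$ where this length is at least $\delta$ is open.

Let $T_0\subset J_1$ be the locus where $Z$ is reduced, the points $z_{2i-1}$ and $z_{2i}$ have the same image in $\mathbb P^2$ for each $i$, and these $\delta$ images are distinct. It is irreducible and locally closed of codimension $n$. Let $T_1$ be its reduced closure in $J_1$.

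On $T_1$ the rank above is constantly $\delta$. So the $\mathcal O_{Z'}$ form a subalgebra of $\mathcal O_Z$ with locally free quotient of rank $\delta$.

Over $X_j(T_1)$ and $X_j^+(T_1)$ we can therefore pinch the universal curve along $Z\to Z'$ [Fe]. This gives a curve $C'$ with
$$\mathcal O_{C'}=\mathcal O_C\times_{\mathcal O_Z}\mathcal O_{Z'}.$$
The family $C'$ is flat and proper of arithmetic genus $j+\delta$, and its formation commutes with base change.

The completed local rings of a geometric fibre of $C'$ along $Z'$ depend only on $Z\to Z'$. So the condition that they are complete intersections defines an open subset $T\subset T_1$, independent of $j$, which contains $T_0$. Put $J^\circ=J_1\setminus(T_1\setminus T)$. Then $J^\circ$ is open in $J$, and $T$ is a closed subvariety of $J^\circ$ of codimension $n$.

## 5. Proof of Theorem A(1)

Let $k\ge1$ and assume $(\ast_j)$ for $j<k$. We first prove $(\ast_k)$ for $N_g$. Fix $g$ and set
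$$d=2g+4,\qquad\delta=\binom d2-g,\qquad n=2\delta.$$

### Step 1. Plane models

Let $H\to N_g$ parametrize the following data on $C$:

* functions $x$ and $y$, regular away from $\infty$, with poles of orders $d$ and $d+1$ at $\infty$, and with leading coefficient $1$ with respect to the tangent vector;
* sections $w_1,\dots,w_\nu$ that span $H^0(C,\mathcal O((d+1)\infty))$.

The variety $H$ is open in an affine bundle over $N_g$. Choose $\nu$ so large that the complement has codimension greater than $k$. Then $CH^k(H)=CH^k(N_g)$.

Since $d$ and $d+1$ are coprime, $f=[1:x:y]$ maps $C$ birationally onto a plane curve $\Gamma$ of degree $d+1$ and arithmetic genus $g+\delta$. Comparing pole orders shows that the equation of $\Gamma$ has the form
$$y^d-x^{d+1}+\sum_{di+(d+1)j<d(d+1)}a_{ij}x^iy^j=0.\tag{2}$$
The monomials in the sum have distinct pole orders, so the $a_{ij}$ are regular functions on $H$.

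Let $A$ be the affine space of all equations (2). Each of them defines a projective curve that meets the line at infinity in a single point, and is smooth there. Each such curve is therefore integral. So *the family of pointed curves $\Gamma$ over $H$ is pulled back from a family of integral plane curves over the affine space $A$.*

The general $\Gamma$ is nodal. Indeed, $H^0(\mathcal O((d-1)\infty))$ surjects onto the functions on any subscheme of length at most $4$ of $C\setminus\infty$. So a vanishing differential, a tangency of two branches, and a triple point impose respectively $2$, $3$ and $4$ conditions on $(x,y)$. The points involved move in only $1$, $2$ and $3$ parameters.

### Step 2. The conductor as an intersection

Take $Y$, $J$ and $T$ as in §4. The pair $(f,w)$ embeds $C$ in $Y$. Let $\mathcal C\to H$ be the universal curve. Sending $(q_1,\dots,q_n)$ to the flag of divisors $Z_i=q_1+\dots+q_i$ defines a morphism $\phi:\mathcal C^n\to J$. It satisfies
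$$\phi^*\zeta_i=(d+1)[q_i=\infty],\qquad\phi^*\Delta_{ij}=[q_i=q_j].\tag{3}$$

At a geometric point of $\mathcal C^n$ we have
$$\mathcal O_Z/\mathcal O_{Z'}=f_*\mathcal O_C/(\mathcal O_\Gamma+f_*I_Z).$$
This module has length at most $\delta$, so $Z'$ has length at least $\delta$. Equality holds exactly when $f_*I_Z\subset\mathcal O_\Gamma$, that is, when $Z$ contains the conductor divisor of $f$.

Since $\Gamma$ is Gorenstein, the conductor has degree $2\delta=n$. So equality holds exactly when $Z$ *is* the conductor. In that case $Z$ avoids $\infty$, and the pinched curve $C'$ is $\Gamma$, which is a local complete intersection.

It follows that $\phi$ lands in $J^\circ$, and that $Q=\phi^{-1}(T)$ is closed in $\mathcal C^n$ and finite over $H$. It is nonempty, because the general $\Gamma$ is nodal. As $T$ has codimension $n$ in the smooth variety $J^\circ$, every component of $Q$ has the expected dimension $\dim H$. Intersection multiplicities of proper components are positive [Fu, §§7.1, 8.2]. Therefore
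$$(Q\to H)_*\,\phi^![T]=a[H]\quad\text{with }a>0.\tag{4}$$

Over $Q_{\rm red}$, the natural map $C'\to\Gamma$ is a map of flat families and an isomorphism on fibres. Hence it is an isomorphism.

### Step 3. Comparing a curve with its pinching

Choose $g'$ so large that Lemma 2.1, for flags of length $n$, applies from genus $g'$ to genus $g$ to both $CH^{k-1}$ and $F^1CH^k$. This uses only $(\ast_j)$ for $j<k$. Then let $G$ be so large that Proposition 3.2 applies to $N_{g',n}$.

Take any $\alpha\in CH^k(N_{G+\delta})$. We will show that $s^{G+\delta-g}\alpha$ is a polynomial in the $\kappa_l$.

Let $\mathcal U$ be the stack of connected reduced projective local complete intersection curves of arithmetic genus $G+\delta$, with a smooth marked point $\infty$, such that $\omega(\infty)^{\otimes r}$ is very ample and has no $H^1$. We fix $r$ large enough that $\mathcal U$ contains $\overline{\mathcal M}_{G+\delta,1}$ and the finitely many families used below. The stack $\mathcal U$ is a quotient stack of finite type. It is smooth, because reduced local complete intersection curves have unobstructed deformations.

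Lift $\alpha$ to $\mathcal M_{G+\delta,1}$ and extend it to a class $\tilde\alpha\in CH^k(\mathcal U)$. For $g\le j\le G$, define classes on $X_j(T)$ by
$$\beta_j=\tilde\alpha(C'\cup E^{G-j})-\tilde\alpha(C\cup E^{G+\delta-j}),\qquad b_j=\beta_j\cap[X_j(T)].$$
The same formula extends $\beta_{j+1}$ to $X^+_{j+1}(T)$, and $\iota^*\beta_{j+1}=\beta_j$. Hence $sb_{j+1}=b_j$.

Over the dense open subset $T_0\subset T$ we have $X_{g'}(T_0)=N_{g',n}\times T_0$, and $C'$ is obtained by gluing $p_{2i-1}$ to $p_{2i}$. Let $\alpha'$ be the pull-back of $\tilde\alpha$ along the corresponding gluing map $\overline{\mathcal M}_{G,n+1}\to\overline{\mathcal M}_{G+\delta,1}$. Gluing pairs of markings on a totally rational curve leaves it totally rational. So over $T_0$,
$$b_{g'}=\alpha'_{[n]}-\alpha'_\emptyset.$$
By Proposition 3.2 and localization,
$$b_{g'}=\gamma_0+\sum_{i=1}^n\psi_i\gamma_i,\qquad\gamma_0\in F^1CH^k(X_{g'}(T)),\quad\gamma_i\in CH^{k-1}(X_{g'}(T)).$$
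Applying $s^{g'-g}$ and Lemma 2.1 gives
$$\beta_g\cap\pi^*[T]=\sum_lP_l\cap\pi^*t_l\quad\text{on }X_g(T),\tag{5}$$
for some $P_l\in\Lambda_n$ and $t_l\in CH^*(T)$.

### Step 4. Evaluating on the plane models

Let $V\subset\mathcal C^n$ be the open set where no $q_i$ equals $\infty$. It contains $Q$. The map $\phi|_V$ lifts tautologically to a morphism of smooth varieties $\Phi:V\to X_g(J^\circ)$, and $\Phi^{-1}(X_g(T))=Q$. Since $\Phi^!\pi^*=\phi^!$, equation (5) gives
$$\Phi^*\beta_g\cap\phi^![T]=\sum_lP_l\cap\phi^!t_l\quad\text{in }CH_*(Q).\tag{6}$$
We push both sides forward to $H$.

On $Q_{\rm red}$, the first term of $\beta_g$ is $\tilde\alpha(\Gamma\cup E^{G-g})$. This is pulled back from $CH^k(A)=0$. The class subtracted from it is the pull-back of $s^{G+\delta-g}\alpha$ from $N_g$. By (4), the left side of (6) pushes forward to $-a\,s^{G+\delta-g}\alpha$.

For the right side, let $i:T\to J^\circ$ be the inclusion. The push-forward of $\phi^!t_l$ to $\mathcal C^n$ is $\phi^*i_*t_l$. The class $i_*t_l$ extends to $J$. By Lemma 4.1 and (3), the right side of (6) therefore pushes forward to a polynomial on $\mathcal C^n$ in the classes
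$$\kappa_l,\qquad\psi_i,\qquad[q_i=q_j],\qquad[q_i=\infty].$$
By the self-intersection formula for diagonals, such a polynomial pushes forward to a polynomial in the $\kappa_l$ and $\psi_\infty$ on $H$ (see [Fa]). Here $\psi_\infty=0$.

Since $a\neq0$ and $CH^k(H)=CH^k(N_g)$, the class $s^{G+\delta-g}\alpha$ is a polynomial in the $\kappa_l$. This proves $(\ast_k)$ for $N_g$.

### Step 5. Markings and parameters

Now let $n$ be arbitrary, and take $G\gg g'\gg g$. By Proposition 3.2, every class in $s^{G-g'}CH^k(N_{G,n})$ is the sum of a class pulled back from $N_{g'}$ and a class $\sum\psi_i\gamma_i$, with each $\gamma_i$ of codimension $k-1$. The map $s^{g'-g}$ takes the first summand into the image of $\Lambda_n$ by Step 4, and the second by $(\ast_{k-1})$. This completes the induction.

Finally, Lemma 2.1 with $c=0$, $T=W$ and disjoint sections gives one inclusion in Theorem A(1). The other holds because $s$ is $\Lambda_n$-linear and $s\pi^*=\pi^*$. ∎

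## 6. Proof of Theorem A(2)

For general $W$, injectivity cannot be checked in cohomology. We first prove it without tangent vectors, using complete families.

**Lemma 6.1.** *Given $n$ and $k$, there is $g\geq2$ such that $\Lambda_n^{\le k}\otimes CH^*(W)\to CH^*(\mathcal M_{g,n}\times W)$ is injective for every $W$.*

*Proof.* It suffices to find $g$ such that, for each $j\le k$, integrals over complete $j$-dimensional varieties $B\to\mathcal M_{g,n}$ span the dual of $\Lambda_n^j$. We can then pull back to $B\times W$ and push forward to $W$.

Consider a complete family over $B$ of smooth curves of genus $g_0\geq2$, with $r$ disjoint sections that all have the same cotangent class $\psi$. Choose integers $e_1,\dots,e_r\ge1$. For all sufficiently divisible $d$, after a finite base change, there is a family of connected degree $d$ covers with ramification index $e_i$ at every point over the $i$-th section, and no other ramification. We may assume that the sections lift.

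Put $x_i=1/e_i$ and $y_l=r-\sum_ix_i^{l+1}$. By Riemann–Hurwitz, the new family satisfies
$$\tilde\psi_i=x_i\psi,\qquad\tilde\kappa_l=d(\kappa_l+y_l\psi^l),\qquad2\tilde g-2=d(2g_0-2+y_0).\tag{7}$$

For every $j$ there is a complete $j$-dimensional family with a section such that $\int\psi^j\ne0$. This is clear for $j=0$. Given such a family for $j$, (7) with $r=1$ gives a cover with $\int\tilde\kappa_j\ne0$. The total space of that cover, with the diagonal section, works for $j+1$. By passing to an étale cover of the curves, we may assume that there are $r=n+j+1$ disjoint sections with the same class $\psi$.

For this family and $P\in\Lambda^j_n$, consider the numbers
$$\int_BP\left(\frac{\kappa_l+y_l\psi^l}{2g_0-2+y_0};\ x_1\psi,\dots,x_n\psi\right).\tag{8}$$
Suppose they vanish for all $(e_i)$. Then (8) vanishes as a rational function of $x_1,\dots,x_r$. The functions $x_1,\dots,x_n,y_0,\dots,y_j$ are algebraically independent, so we may set the denominator equal to $1$.

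If $P\neq0$, let $P_{\rm top}$ be the sum of its terms with the greatest number of $\kappa$-factors. The part of (8) of top degree in $y_1,\dots,y_j$ is then $P_{\rm top}(y;x)\int_B\psi^j$, which is nonzero. So $P=0$.

Thus finitely many of the functionals (8) span the duals of the $\Lambda_n^j$ for $j\le k$. If $2g-2$ is sufficiently divisible, all the corresponding covers can be taken of genus $g$. By (7), their integrals are the functionals (8), up to nonzero scalars and the automorphism $\kappa_l\mapsto(2g-2)\kappa_l$ of $\Lambda_n$. ∎

Next we construct a substitute for $s$ that needs no tangent vector. By [Fa], the class $\lambda_h\lambda_{h-1}$ vanishes on the boundary of $\overline{\mathcal M}_{h,1}$, and $\int\lambda_h\lambda_{h-1}\psi'^{\,h-1}\ne0$, where $\psi'$ is the cotangent class. Let $\epsilon$ be the multiple of $\lambda_h\lambda_{h-1}$ for which $\epsilon\psi'^{\,h-1}$ has degree one. By [GV], $\epsilon\psi'^{\,h-1}=o$.

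Write $\psi_*$ for the cotangent class of the last marking on $\mathcal M_{g,m+1}$. For $h>\dim\mathcal M_{g,m+1}$, put
$$\theta=\epsilon\sum_{i=0}^{h-1}(-\psi_*)^i\psi'^{\,h-1-i}\ \in CH^{3h-2}(\mathcal M_{g,m+1}\times\overline{\mathcal M}_{h,1}).$$
Then $(\psi_*+\psi')\theta=\epsilon(\psi'^{\,h}-(-\psi_*)^h)=0$ for dimension reasons.

Define
$$u:CH^j(\mathcal M_{g+h,m}\times W)\to CH^j(\mathcal M_{g,m+1}\times W)$$
as follows. Extend a class to $\overline{\mathcal M}_{g+h,m}\times W$, pull it back along the gluing map, multiply by $\theta$, and push forward along $\overline{\mathcal M}_{h,1}$.

This is well defined. A class supported on the boundary pulls back to a multiple of $\psi_*+\psi'$ plus a class supported over the boundary of $\overline{\mathcal M}_{h,1}$, and $\theta$ kills both.

Call the elements of $\Lambda_m\otimes CH^*(W)$ *polynomials*. The map $u$ has three properties.

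1. It commutes with multiplication by $\psi_1,\dots,\psi_m$.
2. It sends a polynomial $P$ to a polynomial congruent to $P$ modulo $\psi_*$. This holds because $\kappa_l$ pulls back to $\kappa_l+\psi_*^l$ plus a class of positive degree on $\overline{\mathcal M}_{h,1}$.
3. For $h\gg0$, every $u(\gamma)$ is a polynomial plus a class $\psi_*\gamma'$. Indeed, $\theta\equiv o$ modulo $\psi_*$. So the pull-back of $u(\gamma)$ to $N_{g,m}\times W$, with the last marking as $\infty$, is $s^h$ of the pull-back of $\gamma$ to $N_{g+h,m}\times W$. Theorem A(1) now applies.

Suppose that a polynomial $P$ of degree $k$ vanishes on $N_{G,n}\times W$. Then $P=\psi_\infty\gamma$ on $\mathcal M_{G,n+1}\times W$, with $\gamma$ of codimension $k-1$. For $k=0$ this already gives $P=0$.

For $k\geq1$, take $g$ from Lemma 6.1 for $n+k+1$ markings. If $G\gg0$, there are genera
$$g=g_k\ll\dots\ll g_1\ll g_0=G$$
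such that property 3 holds at each step. Apply $u$ a total of $k$ times. After $i$ steps we have a relation
$$P+P_i=\psi_\infty\psi_{*1}\cdots\psi_{*i}\,\gamma_i.$$
Here $P_i$ is a polynomial in the ideal $(\psi_\infty,\psi_{*1},\dots,\psi_{*i})$, and $\gamma_i$ has codimension $k-1-i$.

In particular $\gamma_k=0$. By Lemma 6.1, $P+P_k=0$ as a polynomial. Setting the $k+1$ extra $\psi$-variables equal to zero gives $P=0$. ∎

## 7. Chow field theories

Let $K=\mathbb C$, and extend the coefficients of Chow groups to $\mathbb C$. Theorem A also applies when $W$ is a product of stacks $\overline{\mathcal M}_{h,r}$, by passing to coarse spaces.

Let $V$ be a finite-dimensional vector space with a nondegenerate symmetric form $\eta$ and a vector $\mathbf 1$. A *Chow field theory with unit* [Pa, §1.4] is a system of $S_n$-equivariant maps $\Omega_{g,n}:V^{\otimes n}\to CH^*(\overline{\mathcal M}_{g,n})$ with the following properties:

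* pull-back along gluing maps is given by contraction with $\eta^{-1}$;
* inserting $\mathbf 1$ is pull-back along the forgetful map;
* $\Omega_{0,3}(v,v',\mathbf 1)=\eta(v,v')$.

The degree zero part $\omega$ makes $V$ a Frobenius algebra. The theory is *semisimple* if this algebra is.

**Proposition 7.1.** *Two semisimple Chow field theories with unit that have the same image in cohomology are equal.*

*Proof.* Suppose that $\Omega\ne\Omega'$. They have the same $\omega$. Let $k\geq1$ be the least codimension in which they differ for some $(g,n)$, and let $\Theta$ be the codimension $k$ part of $\Omega-\Omega'$. It is homologically trivial. By the minimality of $k$, it has the following property.

> (P) The pull-back of $\Theta$ along the gluing map of a stable graph is the sum, over the vertices, of the contraction of $\Theta$ at that vertex with $\omega$ at all other vertices.

The primitive idempotents span $V$, and forgetful pull-back is injective. So we reach a contradiction if we show that
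$$\Theta_{g,n+1}(e,v_1,\dots,v_n)=0$$
for every stable $(g,n+1)$, every primitive idempotent $e$, and all $v_i$. Put $c=\eta(e,e)\ne0$ and
$$\theta_G=c^G\,\Theta_{G,n+1}(e,v_1,\dots,v_n),$$
with $e$ inserted at $\infty$. Adding a handle multiplies $e$ by $c^{-1}$. So by (P), $\theta_{G+1}$ pulls back to $\theta_G$ under $C\mapsto C\cup E$.

**Smooth curves.** The restrictions of the $\theta_G$ to $N_{G,n}$ are compatible under $s$. By Theorem A they are all given by one element of $\Lambda_n$. This element vanishes in cohomology for all $G$. It is therefore zero, because the $\kappa$- and $\psi$-classes are independent in stable cohomology [Lo]. So $\Theta_{G,m+1}(e,\dots)$ vanishes on $N_{G,m}$ for all $G\geq2$, all $m$, and all insertions.

**The stratification.** Fix $g$ and $n$, and let $G\ge g+2$. Call the component of a curve that contains $\infty$ *special*. Let $\mathcal Y_G$ be the stack of stable genus $G$ curves with markings $\infty,p_1,\dots,p_n$ and a nonzero tangent vector at $\infty$, whose special component has geometric genus at least $G-g$.

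The *type* $\tau$ of such a curve is the stable graph obtained from its dual graph by contracting all edges that do not meet the special vertex. Let $G-a$ be the genus of the special vertex, and let $m+1$ be its valence. Recording $a$ in place of $G-a$, we get a finite set of types that is independent of $G$.

The curves of type $\tau$ form a smooth locally closed substack. The gluing map
$$\xi_\tau:N_{G-a,m}\times W_\tau\to\mathcal Y_G$$
is an $\operatorname{Aut}(\tau)$-torsor over it. Here $W_\tau$ is the product of the spaces of stable curves attached to the other vertices. The normal bundle has Euler class
$$e_\tau=\prod_{\text{edges }\{h,h'\}}(-\psi_h-\psi_{h'}).$$

If the type changes under specialization, then either $a$ increases, or $a$ is unchanged and $m$ decreases. Order the types $\tau_0,\tau_1,\dots$ by increasing $(a,-m)$, lexicographically. Then the union $\mathcal Y_G^i$ of the strata $\tau_0,\dots,\tau_i$ is open, and $\mathcal Y^0_G=N_{G,n}$.

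As in §2, add to $\mathcal Y^i_{G+1}$ the divisor of curves $C\cup E'$ with $C$ of one of the types $\tau_0,\dots,\tau_i$. This defines $s:CH^*(\mathcal Y^i_{G+1})\to CH^*(\mathcal Y^i_G)$, and $s\theta_{G+1}=\theta_G$. The closure of the stratum $\tau_i$ is transverse to the added divisor, and is covered by the partial compactification of $N_{G+1-a,m}\times W_{\tau_i}$ used in §2. Hence $s\,\xi_{\tau_i*}=\xi_{\tau_i*}\,s$.

**Induction over the strata.** We show that $\theta_G$ vanishes on $\mathcal Y_G^i$ for all $G$. The case $i=0$ was done above. Let $i\geq1$ and $\tau=\tau_i$. It suffices to treat large $G$.

Take $G'\gg G$. By induction, $\theta_{G'}=\xi_{\tau*}\gamma$ on $\mathcal Y^i_{G'}$ for some $\gamma$. Applying $s^{G'-G}$ and Theorem A(1), we get
$$\theta_G=\xi_{\tau*}P\quad\text{on }\mathcal Y^i_G,\qquad P\in\Lambda_m\otimes CH^*(W_\tau).$$
By averaging, we may assume that $P$ is $\operatorname{Aut}(\tau)$-invariant. The self-intersection formula then gives $\xi_\tau^*\theta_G=|\operatorname{Aut}\tau|\,e_\tau P$.

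On the other hand, the term of the special vertex in (P) vanishes, by the case of smooth curves. So $\xi_\tau^*\theta_G=1\otimes w_\tau$ for some $w_\tau\in CH^k(W_\tau)$. By Theorem A(2),
$$|\operatorname{Aut}\tau|\,e_\tau P=1\otimes w_\tau\quad\text{in }\Lambda_m\otimes CH^*(W_\tau).$$

Grade this ring by the degree in $\Lambda_m$. The graph $\tau$ has at least one edge, and every edge meets the special vertex. So the leading term of $e_\tau$ is a nonzero element of $\Lambda_m$ of positive degree, and it is not a zero divisor. This forces $P=0$, which completes the induction. It also forces $w_\tau=0$.

**Conclusion.** Take the type with a single edge, joining the special vertex of genus $G-g$ to a vertex of genus $g$ that carries $p_1,\dots,p_n$. For this type, (P) gives $w_\tau=c^g\,\Theta_{g,n+1}(e,v_1,\dots,v_n)$. So this class vanishes, as required. ∎

**Proof of Theorem B.** Teleman's theorem ([Te]; see [Pa, Theorem 7]) states that a semisimple cohomological field theory with unit equals $R.\omega$ for a unique symplectic series $R\in\mathrm{Id}+z\operatorname{End}(V)[[z]]$. Here $R.\omega$ is an explicit sum of tautological classes over stable graphs. The same sum defines a Chow field theory with unit [Pa, §1.4], since the verification of the axioms in [PPZ, §2] uses only identities that hold in Chow. Now apply Proposition 7.1. ∎

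**Proof of Corollary C.** By work of Polishchuk and Vaintrob, Witten's classes form a Chow field theory with unit. Its shift along $re_{r-2}$ is semisimple, and Witten's class is a homogeneous component of the shifted class [Pa, §2].

The Chern characters of the Verlinde bundles form a Chow field theory with unit, because factorization and propagation of vacua are isomorphisms of algebraic vector bundles. Its Frobenius algebra is the Verlinde algebra, which is semisimple [MOPPZ]. Theorem B applies in both cases. ∎
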